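# Beyond the square-root barrier for partitions, class numbers and modular forms modulo primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\ell$ be an odd prime. We prove that a holomorphic modular form of half-integral weight is either supported modulo $\ell$ on finitely many square classes, or has $\gg X^{2/3}/\log X$ coefficients of index at most $X$ that are nonzero modulo $\ell$. The previous exponent was $1/2$. We also obtain power improvements for forms with poles. As applications, $p(n)$ lies in any given class modulo $\ell^j$ $(\ell\ge5)$ for $\gg X^{2/3}/\log X$ integers $n\le X$, and takes each parity $\gg X^{4/5}/(\log X)^2$ times in every arithmetic progression. Along an unbounded sequence of $X$, we raise the exponent in the Kohnen–Ono theorem on indivisibility of class numbers from $1/2$ to $2/3$.

## 1. Introduction

Euler's recurrence for the partition function, and the family of recurrences found by Gomez, Ono, Saad and Singh [GOSS], come from multiplying $1/\eta$ by a theta series to reach integral weight. Multiplication by a theta series is also the standard way to show that $p(n)$ is often nonzero modulo a prime. But such a recurrence has about $\sqrt n$ terms, so one nonzero value of $p$ can account for $\sqrt X$ nonzero sums below $X$. The method therefore stops at $\sqrt X$, while the truth is expected to have order $X$.

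To my knowledge, the best previous results are the following.

* **General forms.** Bellaïche, Green and Soundararajan [BGS] proved that a weakly holomorphic form of half-integral weight that is nonconstant modulo $\ell$ has $\gg\sqrt X/\log\log X$ nonzero coefficients modulo $\ell$ up to $X$. For odd $\ell$ this is also the record for $p(n)$.
* **Residue classes.** For $\ell\ge5$, Ahlgren and Boylan [AB], following Bruinier and Ono [BO], proved that $p(n)\equiv r\pmod{\ell^j}$ for $\gg\sqrt X/\log X$ integers $n\le X$. For $r=0$ a positive proportion is known [AO].
* **Parity.** Parkin and Shanks [PS] conjectured that each parity has density $1/2$. L. Wang [W] recently passed the exponent $1/2$, proving that each parity occurs $\gg X^{3/4}/(\log X\log\log X)$ times. His proof uses identities special to $1/\eta$ modulo $2$. Radu [R] completed the proof that both parities occur infinitely often in every progression.
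* **Class numbers.** For $\ell\ge5$, Kohnen and Ono [KO] proved that $\gg\sqrt X/\log X$ imaginary quadratic fields with $|D|\le X$ have class number prime to $\ell$.

We improve each of these exponents. Implied constants may depend on everything except $X$, which is large.

**Theorem 1.** Fix integers $A\ge1$, $B$ and $r$.

1. Each parity is taken by $p(n)$ for $\gg X^{4/5}/(\log X)^2$ integers $n\le X$ with $n\equiv B\pmod A$.
2. We have $p(n)\not\equiv r\pmod 3$ for $\gg X^{8/13}/(\log X)^2$ integers $n\le X$ with $n\equiv B\pmod A$. The same holds modulo a prime $\ell\ge5$ if $\ell\nmid A$ or $\left(\frac{1-24B}{\ell}\right)=1$.
3. For every prime $\ell\ge5$ and every $j\ge1$,
$$\#\{n\le X:\ p(n)\equiv r \pmod{\ell^j}\}\gg \frac{X^{2/3}}{\log X}.$$

**Theorem 2.** Let $\ell\ge5$ be prime. Let $\mathcal D(X)$ be the set of fundamental discriminants $-X\le D<0$ with $\ell\nmid h(D)$. Then
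$$\sum_{D\in\mathcal D(X)}|D|^{-1/2}\gg \frac{X^{1/6}}{\log X}.$$
Consequently there is $\delta>0$ such that, for all large $Z$, some $X\in[Z,Z^4]$ satisfies
$$\#\mathcal D(X)\ge\delta\,\frac{X^{2/3}}{\log X}.$$

The bound of [KO] gives only $\log\log X$ for the weighted sum. I do not obtain the unweighted bound for every $X$.

Both theorems follow from a general result. Fix a prime $\ell$ and a valuation $v$ on $\overline{\mathbb Q}\subset\mathbb C$ with $v(\ell)=1$. Unless another modulus is shown, congruences between algebraic numbers or series are taken modulo the maximal ideal of $v$. Write $L_\ell$ for the $\ell$-part of an integer $L$.

Let $f=\sum\alpha(n)q^n$ be a weakly holomorphic modular form of weight $k\in\frac12\mathbb Z$ on $\Gamma_1(L)$, with $v$-integral coefficients in a number field. Call $f$ **polar** if, for some $\sigma\in\Gamma_0(L_\ell)$, the expansion of $f|\sigma$ has a coefficient $\not\equiv0$ at a negative exponent. Holomorphic forms are not polar. A form whose reduction has a pole at $\infty$ is polar. Put
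$$S_f(X)=\#\{1\le n\le X:\ \alpha(n)\not\equiv0\}.$$

**Theorem 3.**

* **(a)** Suppose that $\ell$ is odd, $k\notin\mathbb Z$ and $f$ is not polar. Then either the reduction of $f$ is supported on finitely many square classes $\{dm^2:m\in\mathbb Z\}$, or $S_f(X)\gg X^{2/3}/\log X$.
* **(b)** If $\ell$ is odd, $k\notin\mathbb Z$ and $f$ is polar, then $S_f(X)\gg X^{8/13}/(\log X)^2$.
* **(c)** If $\ell=2$ or $k\in\mathbb Z$, and $f$ is polar, then $S_f(X)\gg X^{4/5}/(\log X)^2$.

In (b) and (c), the same bound holds for the number of $n\le X$ at which the reduction of $\alpha(n)$ differs from any given periodic sequence.

The exception in (a) is necessary, as theta series show. For odd $\ell$ and half-integral weight there is thus a gap: $S_f(X)$ is either $O(X^{1/2})$ or at least $X^{8/13-o(1)}$.

**The method.** For a prime $p$, the form $f|U_p$ has level $p$, apart from a fixed factor. Splitting it into residue classes modulo $p$ raises the level only to $p^2$, just as for a form of level one. About half of the pieces are conjugate, so they are nonzero as soon as one of them is. A Sturm-type bound for their product shows that a typical piece begins before $q^{Cp^2}$. This gives $\gg p$ nonzero coefficients $\alpha(n)$ with $p\mid n$ and $n\ll p^3$. Different primes give almost disjoint sets, and the exponent $2/3$ follows.

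When $f$ has poles, we also split modulo a large power $N$ of $\ell$. At the cusps that matter modulo $\ell$, a pole affects only $O(1)$ of these $N$ pieces, so its cost is divided by $N$.

Several ingredients have precedents. Sturm's bound is applied to $f|U_p$ in [KO], and Lemmas 9 and 10 are close to results of Bruinier [Br] and Ono–Skinner [OS]. Radu [R] uses the $q$-expansion principle to permute progressions. Wang [W] also counts indices through a large prime factor. The trace argument in Lemma 6 follows Serre [Se1], and Lemma 8 is a form of Mazur's level-lowering argument [M].

## 2. Preliminaries

A *form* is a weakly holomorphic modular form on a congruence subgroup with coefficients in a number field. In half-integral weight we use Shimura's convention [Sh], based on $\theta=\sum_{n\in\mathbb Z}q^{n^2}$. We always enlarge $L$ so that $4\ell\mid L$.

Write $e(x)=e^{2\pi ix}$ and $T^x=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$. The entries of a matrix under discussion are called $a,b,c,d$. Put
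$$F|\beta=(\det\beta)^{k/2}(cz+d)^{-k}F(\beta z),$$
using the principal branch. In half-integral weight this is an action up to sign.

For $\gamma\in \mathrm{SL}_2(\mathbb Z)$, the series $F|\gamma$ has coefficients in a number field and bounded denominators. Let $v(F)$ be the least valuation of a coefficient of $F$. By Gauss's lemma, $v(FG)=v(F)+v(G)$. If $v(F)\ge0$, let $\bar F$ be the reduction, $\operatorname{supp}\bar F$ its set of exponents, and $\operatorname{ord}\bar F$ the least exponent.

We use the $q$-expansion principle of Deligne and Rapoport [DR, VII, Cor. 3.12]; see also [R].

> **(Q)** If $F$ is a form on $\Gamma(L)$ and $\sigma\in\Gamma_0(L_\ell)$, then $v(F|\sigma)=v(F)$.

The cited result concerns holomorphic forms of integral weight over $\mathbb Q(\zeta_L)$. The general case follows by extending scalars, multiplying by a power of $\Delta$, and squaring.

We also use the following standard facts [Sh, §1]. Keeping only the exponents in one class modulo $M$ turns a form on $\Gamma_1(L)$ into a form on $\Gamma_1(LM^2)$. The form $\theta(mz)$ has level $4m$ and character $\left(\frac{4m}{\cdot}\right)$. If $f$ has half-integral weight $k$ on $\Gamma_1(L)$ and $p\equiv1\pmod L$ is prime, then $f|U_p=\sum\alpha(pn)q^n$ is a form on $\Gamma_1(L)\cap\Gamma_0(Lp)$ with character $\left(\frac{4p}{\cdot}\right)$, and
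$$f|T(p^2)=\sum\Big(\alpha(p^2n)+\Big(\frac np\Big)p^{k-3/2}\alpha(n)+p^{2k-2}\alpha(n/p^2)\Big)q^n \tag{1}$$
is a form on $\Gamma_1(L)$.

Let $f$ be a form on $\Gamma_1(L)$ with $v(f)\ge0$. Up to multiplying its coefficients by roots of unity, $f|\gamma$ depends only on the first column of $\gamma$ modulo $L$. Hence $v(f|\gamma)$ is bounded below, and the set
$$\mathcal E(f)=\{x<0:\ x\in\operatorname{supp}\overline{f|\sigma}\text{ for some }\sigma\in\Gamma_0(L_\ell)\}$$
is finite.

By strong approximation, we may change $\sigma\in\Gamma_0(L_\ell)$ within its class modulo $L$ so that $c$ is divisible by any given power of $\ell$. At the same time we may prescribe $\sigma$ modulo any integer prime to $L$. In particular, being polar does not depend on the choice of $L$.

**Lemma 4.** Let $\beta$ be an upper triangular integer matrix with positive diagonal and determinant $m$. Let $\gamma\in\mathrm{SL}_2(\mathbb Z)$, and let $g$ be the gcd of the first column of $\beta\gamma$. Choose $\gamma'\in\mathrm{SL}_2(\mathbb Z)$ whose first column is that column divided by $g$.

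Then $g\mid m$, and $F|\beta|\gamma$ is obtained from $F|\gamma'$ by multiplying the exponents by $g^2/m$, and the coefficients by $(g^2/m)^{k/2}$ and roots of unity. If $\ell\nmid m$ and $\gamma\in\Gamma_0(\ell^e)$, then $\gamma'\in\Gamma_0(\ell^e)$.

*Proof.* We have $\beta\gamma=\gamma'\left(\begin{smallmatrix}g&*\\0&m/g\end{smallmatrix}\right)$ with integer entries. The lower left entry of $\beta\gamma$ is a multiple of that of $\gamma$. ∎

From now on, $N$ denotes an even power of $\ell$, possibly $1$. For a series with exponents in $\mathbb Z_{(\ell)}$, let $\Pi_r$ keep the terms whose exponents lie in $r+N\mathbb Z_{(\ell)}$. For $\gamma\in\mathrm{SL}_2(\mathbb Z)$ we have the identity
$$T^x\gamma\,T^{-d^2x}=\begin{pmatrix}a+cx&b-bcdx-cd^2x^2\\ c&d-cd^2x\end{pmatrix}. \tag{2}$$

**Lemma 5.** Let $H$ be a form of integral weight on $\Gamma_1(L)\cap\Gamma_0(LN)$, or of half-integral weight on $\Gamma_1(L)$. For $\sigma\in\Gamma_0(L_\ell N^2)$, the exponents of $H|\sigma$ lie in $\mathbb Z_{(\ell)}$, and
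$$(\Pi_rH)|\sigma=\Pi_{ra^2}(H|\sigma).$$

*Proof.* Suppose first that the weight is integral, and put $L'=L/L_\ell$. The matrix $\sigma T^{L'}\sigma^{-1}$ fixes $H$, so $H|\sigma$ has exponents in $\frac1{L'}\mathbb Z$. On such series,
$$\Pi_rF=\frac1N\sum_{j\bmod N}e(-rjL'/N)\,F|T^{jL'/N}.$$
For $x=jL'/N$ we have $cx\in LN\mathbb Z$ and $cx^2\in L\mathbb Z$. By (2), the matrix $T^x\sigma T^{-d^2x}$ is congruent to $\sigma$ modulo $L$, and the bottom rows agree modulo $LN$. Hence $H|T^x\sigma=H|\sigma T^{d^2x}$. Now sum over $j$, using $ad\equiv1\pmod N$.

In half-integral weight, apply this to $H(z)\theta(Nz)$. We have $\theta(Nz)|\sigma=(\theta|\sigma')(Nz)$, where $\sigma'=\left(\begin{smallmatrix}a&Nb\\c/N&d\end{smallmatrix}\right)$. The exponents of $\theta|\sigma'$ lie in $\frac14\mathbb Z$. If $\ell=2$ they lie in $\mathbb Z$, because then $\sigma'\in\Gamma_0(4)$. So $\theta(Nz)$ and $\theta(Nz)|\sigma$ both have exponents in $N\mathbb Z_{(\ell)}$. Multiplication by either commutes with the projections, and the theta factor cancels. ∎

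The next bound requires no control of pole orders at the cusps.

**Lemma 6.** Let $\Phi$ be a form of integral weight $w$ on $\Gamma_0(\ell^e)$, where $e\ge1$. Suppose that $v(\Phi)=0$ and that $v(\Phi|\gamma)\ge-V$ for all $\gamma\in\mathrm{SL}_2(\mathbb Z)$. Then
$$\operatorname{ord}\bar\Phi\le \frac w{12}+\ell^e\Big(\frac V{12}+1\Big).$$

*Proof.* The weight $w$ is even, since $\Phi\ne0$. Put $R=\lfloor V/12\rfloor+1$ and
$$\Psi=\big(\Delta(\ell^{e-1}z)/\Delta(\ell^ez)\big)^R=q^{-R\varphi(\ell^e)}+\cdots\in\mathbb Z((q)).$$
This has weight $0$ on $\Gamma_0(\ell^e)$. By Lemma 4, $\Delta(mz)|\gamma$ equals $(\gcd(m,c)/m)^{12}$ times an integral series with unit leading coefficient. If $\gamma\notin\Gamma_0(\ell^e)$, then $\gcd(\ell^{e-1},c)=\gcd(\ell^e,c)$, and so $v(\Psi|\gamma)=12R>V$.

Let $n=\operatorname{ord}\overline{\Phi\Psi}$. It suffices to show that $12n\le w$. Otherwise some product $E=E_4^iE_6^j$ has weight $12n-w+2$. Then $\Xi=\Phi\Psi E\Delta^{-n}$ has weight $2$, and its constant term is a unit. The trace
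$$\sum_{\gamma\in\Gamma_0(\ell^e)\backslash\mathrm{SL}_2(\mathbb Z)}\Xi|\gamma$$
is congruent to $\Xi$, because every other term has positive valuation. But a weakly holomorphic form of weight $2$ and level one has constant term zero, by the residue theorem. This is a contradiction. ∎

## 3. The dissection bound

**Proposition 7.** Fix $\ell$, $L$, an integer $k$ and $C\ge1$. Let $P$ be $1$ or a prime not dividing $L$, let $N$ be an even power of $\ell$, and let $Y\ge0$. Let $G$ be a form of weight $k$ on $\Gamma_1(L)\cap\Gamma_0(LPN)$ with $v(G)\ge0$. Assume:

1. $v(G|\gamma)\ge-C\log 2N$ for all $\gamma\in\mathrm{SL}_2(\mathbb Z)$.
2. The negative exponents of the series $\overline{G|\sigma}$, for $\sigma\in\Gamma_0(L_\ell N^2)$, are all at least $-Y$. Together they lie in at most $C$ classes modulo $N\mathbb Z_{(\ell)}$.
3. Some $r\in\operatorname{supp}\bar G$ satisfies $\gcd(r,P)=1$ and $\gcd(r,N)\le C$.

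Then $\gg PN$ residue classes modulo $PN$ contain an element of $\operatorname{supp}\bar G$ that is at most
$$C'\Big(P^2N^2\log 2N+\frac{P^3Y}{N}\Big).$$
Both $C'$ and the implied constant depend only on $\ell,L,k,C$.

*Proof.* Put $M=PN$, $\ell^e=L_\ell N^2$ and $\Gamma=\Gamma_1(L)\cap\Gamma_0(LM^2)$.

*Step 1: conjugate pieces.* The part of $G$ with exponents congruent to $s$ modulo $M$ is
$$G_s=\frac1M\sum_{j\bmod M}e(-js/M)\,G|T^{j/M}.$$
For $\gamma\in\Gamma$ and $x=j/M$, the matrix in (2) lies in $\Gamma$. Therefore
$$G_s|\gamma=G_{sa^2}\qquad(\gamma\in\Gamma). \tag{3}$$

Let $U$ be the group of units modulo $LM$ that are $1$ modulo $L$. It has order $\varphi(P)N$, and each of its elements is represented by the upper left entry of some $\gamma\in\Gamma$. By (3), (Q) and hypothesis 3, we have $v(G_{ru^2})=0$ for every $u\in U$.

Hypothesis 3 also shows that $ru^2$ lies in a given class modulo $M$ for $O(1)$ elements $u\in U$. Likewise, it lies in a given class modulo $N$ for $O(|U|/N)$ elements $u$.

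*Step 2: the norm.* The product $\prod_uG_{ru^2}$ is invariant under $\Gamma$. Hence
$$\Phi=\prod_{\sigma\in\Gamma\backslash\Gamma_0(\ell^e)}\ \prod_{u\in U}G_{ru^2}|\sigma$$
is a form on $\Gamma_0(\ell^e)$. There are $O(P^2)$ cosets $\sigma$, and $O(P)$ of them have $P\mid c$. By (Q), every factor has valuation $0$.

Apply Lemma 4 with $\beta=\left(\begin{smallmatrix}M&j\\0&M\end{smallmatrix}\right)$. Together with hypothesis 1, it gives
$$v(G_s|\gamma)\ge-(|k|+1)v(N)-C\log2N\qquad(\gamma\in\mathrm{SL}_2(\mathbb Z)).$$
Since $\Phi$ has $O(P^2|U|)$ factors, Lemma 6 yields
$$\sum_{\sigma,u}\operatorname{ord}\overline{G_{ru^2}|\sigma}=\operatorname{ord}\bar\Phi\le O\big(|U|\,P^2N^2\log2N\big). \tag{4}$$

*Step 3: few factors have poles.* Write $G_s=\Pi_sH_s$, where
$$H_s=\frac1P\sum_{j\bmod P}e(-js/P)\,G|T^{j/P}.$$
By (2), $H_s$ is a form on $\Gamma_1(LP^2)\cap\Gamma_0(LP^2N)$. Lemma 5 gives
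$$G_s|\sigma=\Pi_{sa^2}(H_s|\sigma)\qquad(\sigma\in\Gamma_0(\ell^e)).$$

By Lemma 4, every negative exponent of $\overline{H_s|\sigma}$ has the form $(g/P)^2x$. Here $x$ is one of the exponents in hypothesis 2, and
$$g=\gcd(Pa+jc,\,Pc)\in\{1,P,P^2\}.$$
These exponents lie in at most $3C$ classes modulo $N$, which do not depend on $s$. By Step 1, for each $\sigma$ only $O(|U|/N)$ of the series $\overline{G_{ru^2}|\sigma}$ have negative order.

Such an order is always at least $-P^2Y$. If $P\nmid c$, then $g\le P$ and the order is at least $-Y$. So the negative terms in (4) have total absolute value
$$\ll\frac{|U|}{N}\,\big(P\cdot P^2Y+P^2\cdot Y\big)\ll|U|\,\frac{P^3Y}{N}.$$

*Step 4: conclusion.* Move the negative terms in (4) to the right, and keep only the positive terms with $\sigma=1$. We obtain
$$\frac1{|U|}\sum_{u\in U}\max\big(0,\operatorname{ord}\bar G_{ru^2}\big)\ll P^2N^2\log2N+\frac{P^3Y}{N}.$$
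At least half of the terms are at most twice the average. By Step 1 they represent $\gg PN$ distinct classes modulo $M$. ∎

## 4. Finding one coefficient

To apply Proposition 7 to $f|U_p$, we need one index $n\in\operatorname{supp}\bar f$ with $p\,\|\,n$.

**Lemma 8.** Let $p\nmid L$ be prime. Let $G$ be a form of integral weight on $\Gamma_1(L)\cap\Gamma_0(Lp)$ with $v(G)\ge0$, and suppose that $\bar G$ is a series in $q^p$. Then $H(z)=G(z/p)$ satisfies $H|\gamma\equiv H$ for all $\gamma\in\Gamma_1(L)$.

*Proof.* By (Q), the elements $\gamma\in\Gamma_1(L)$ with $H|\gamma\equiv H$ form a subgroup. It contains $\Gamma'=\{\gamma\in\Gamma_1(L):p\mid b\}$, which fixes $H$. It contains $T$ by hypothesis. These generate $\Gamma_1(L)$, because their images generate $\mathrm{SL}_2(\mathbb F_p)$ and $\Gamma'$ contains the kernel of reduction modulo $p$. ∎

**Lemma 9.** Let $\ell$ be odd, and let $f$ have half-integral weight on $\Gamma_1(L)$, with $v(f)\ge0$. Suppose that $f$ is polar, or that $\operatorname{supp}\bar f$ is not contained in finitely many square classes. Then there is a reduced residue class, contained in $1+L\mathbb Z$, such that every large prime $p$ in it exactly divides some $n\in\operatorname{supp}\bar f$.

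*Proof.* Suppose that $p\equiv1\pmod L$ exactly divides no element of the support. Lemma 8 applies to $(f|U_p)(z)\,\theta(pz)$. It shows that the reduction of
$$H=\theta(z)\,(f|U_p)(z/p)=p^{k-1}\theta\sum_{j=0}^{p-1}f\Big|\begin{pmatrix}1&pj\\0&p^2\end{pmatrix} \tag{5}$$
is invariant under $\Gamma_1(L)$.

*The polar case.* Choose $\sigma\in\Gamma_0(L_\ell)$ with $x=\operatorname{ord}\overline{f|\sigma}<0$. Choose $\sigma_1,\sigma_2\equiv\sigma\pmod L$ whose upper left entries satisfy $p^2\mid a_1$ and $p\nmid a_2$. By the invariance and (Q), $H|\sigma_1\equiv H|\sigma_2$.

Apply Lemma 4 to the terms of (5). For $\sigma_2$ we always have $g=1$, so $\operatorname{ord}\overline{H|\sigma_2}\ge-O(1)$. For $\sigma_1$ we have $g=p$ when $j\ne0$, and these terms also have order at least $-O(1)$. When $j=0$ we have $g=p^2$, and $\gamma'$ has the same first column as $\sigma$ modulo $L$. This term has order $p^2x+O(1)$. For large $p$ this is a contradiction.

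*The non-polar case.* The group $\Gamma'$ has index $p+1$ in $\Gamma_1(L)$, and $p+1\equiv2\pmod\ell$ is a unit. The average $H_1$ of $H$ over $\Gamma'\backslash\Gamma_1(L)$ is therefore a form on $\Gamma_1(L)$ with
$$H_1\equiv H\equiv\theta\cdot(f|U_{p^2}).$$
Put $J=\theta\cdot(f|T(p^2)-f)-H_1$. By (1),
$$J\equiv\theta\cdot\Big(\sum_n\Big(\Big(\frac np\Big)-1\Big)\alpha(n)q^n+f(p^2z)\Big). \tag{6}$$

The form $J$ is a $v$-integral linear combination of series $(\theta\cdot f|\beta)|\gamma$, with $\gamma\in\Gamma_1(L)$ and $\beta$ upper triangular of determinant $1$ or $p^2$. By Lemma 4, $J$ is not polar, and its valuations at all cusps are bounded below independently of $p$. Proposition 7 with $P=N=1$ and $Y=0$ gives an integer $b_0\ge1$, independent of $p$, such that $\bar J=0$ or $\operatorname{ord}\bar J\le b_0$.

Choose $n_1\in\operatorname{supp}\bar f$ that is divisible to an odd power by a prime not dividing $L\,b_0!$. By quadratic reciprocity, there is a reduced residue class whose primes satisfy
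$$p\equiv1\pmod{8L\,b_0!},\qquad\Big(\frac{n_1}p\Big)=-1.$$
For these primes $\left(\frac np\right)=1$ when $1\le n\le b_0$, and the constant terms in (6) cancel. So $\operatorname{ord}\bar J>b_0$. But the second factor in (6) has coefficient $-2\alpha(n_1)\not\equiv0$ at $q^{n_1}$, so $\bar J\ne0$. This is a contradiction. ∎

The next lemma makes the hypothesis on square classes easy to check.

**Lemma 10.** Let $f$ be a form on $\Gamma_1(L)$ with $v(f)\ge0$, where $4\ell\mid L$. If $\operatorname{supp}\bar f$ lies in finitely many square classes, then the squarefree part of each nonzero element of the support divides $L$.

*Proof.* Let $d_1,\dots,d_t$ be the distinct squarefree parts that occur. Suppose that a prime $p\nmid L$ divides $d_1$, and let $n_1\in\operatorname{supp}\bar f$ have squarefree part $d_1$.

For each $i\ge2$ choose a large prime $Q_i$ with $\left(\frac{d_1d_i}{Q_i}\right)=-1$. Keep only the exponents congruent to $n_1$ modulo every $Q_i$, and square the resulting form. We obtain a form $G$ of integral weight $w$ on some $\Gamma_1(L_1)$, with $L\mid L_1$ and $p\nmid L_1$. Its reduction is a nonconstant series in $q^p$.

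Apply Lemma 8 with $\gamma\in\Gamma_1(L_1)$ such that $p\mid a$. Since
$$\begin{pmatrix}1&0\\0&p\end{pmatrix}\gamma=\begin{pmatrix}a/p&b\\c&pd\end{pmatrix}\begin{pmatrix}p&0\\0&1\end{pmatrix},$$
we get $G(z)\equiv p^w(\langle p\rangle G)(p^2z)$, where $\langle p\rangle$ is the diamond operator of level $L_1$.

Represent $\langle p\rangle$ by a matrix in $\Gamma_0(L_1p^2)$. It commutes with $z\mapsto p^2z$, and it preserves congruences by (Q). Iterating, we find that $\bar G$ is a series in $q^{p^{2i}}$ for every $i$. So $\bar G$ is constant, a contradiction. ∎

## 5. Proof of Theorem 3

**A reduction for polar forms.** Let $x<0$ occur in $\overline{f|\sigma}$. Choose an even power $N_1$ of $\ell$ with $v(N_1)>v(x)$. We may assume that $\sigma\in\Gamma_0(L_\ell N_1^2)$. Keep only the exponents of $f$ in the class $r$ defined by $ra^2\equiv x\pmod{N_1}$. By Lemma 5, the resulting form is still polar. After enlarging $L$, we may therefore assume in (b) and (c) that all exponents of $f$ have the same finite $\ell$-adic valuation.

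**Parts (a) and (b).** In (a), assume that the support is not contained in finitely many square classes, and take $N=1$. In (b), $N$ is chosen below. Let $p\in(Z,2Z]$ run over the $\gg Z/\log Z$ primes supplied by Lemma 9, and put
$$G=(f|U_p)(z)\,\theta(pNz).$$
The two quadratic characters cancel, so $G$ has integral weight on $\Gamma_1(L)\cap\Gamma_0(LpN)$. Since $\theta(pNz)\in1+q^{pN}\mathbb Z[[q^{pN}]]$, the series $\bar G$ and $\overline{f|U_p}$ have the same least exponent in each class modulo $pN$.

We check the hypotheses of Proposition 7 with $P=p$ and with $C$ independent of $p$ and $N$.

1. We have $f|U_p=p^{k/2-1}\sum_jf|\left(\begin{smallmatrix}1&j\\0&p\end{smallmatrix}\right)$. By Lemma 4, its valuations at all cusps are at least $-O(1)$. Those of $\theta(pNz)$ are at least $-v(N)/2-O(1)$.
2. Let $\sigma\in\Gamma_0(L_\ell N^2)$. By Lemma 4, the negative exponents of $\overline{f|U_p|\sigma}$ lie in $p\,\mathcal E(f)\cup p^{-1}\mathcal E(f)$. The series $\theta(pNz)|\sigma$ is integral, with nonnegative exponents in $N\mathbb Z_{(\ell)}$. So we may take $Y=0$ in (a) and $Y=O(p)$ in (b).
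3. Lemma 9 gives an exponent $r$ prime to $p$. The gcd of $r$ and $N$ is bounded: trivially in (a), and by the reduction above in (b).

Thus each $p$ gives $\gg ZN$ positive multiples $n$ of $p$ with $\alpha(n)\not\equiv0$ and
$$n\ll Z^3\ \text{ in (a)},\qquad n\ll Z^3N^2\log2N+Z^5/N\ \text{ in (b)}.$$
With the choices below, $n<Z^5$. Each $n$ then arises from at most four primes $p$, so we obtain $\gg Z^2N/\log Z$ distinct indices.

In (a), take $Z$ to be a small constant times $X^{1/3}$. This gives $S_f(X)\gg X^{2/3}/\log X$.

In (b), take $Z=(N^3\log N)^{1/2}$. We obtain $\gg N^4$ indices of size $\ll N^{13/2}(\log N)^{5/2}$. Taking the largest admissible $N$ gives
$$S_f(X)\gg X^{8/13}(\log X)^{-20/13}.$$

**Part (c).** If $\ell=2$ and $k\notin\mathbb Z$, replace $f$ by $f\theta\equiv f$. This form is still polar, because $\theta|\sigma$ is a root of unity times $\theta$ for $\sigma\in\Gamma_0(4)$. So we may assume that $k\in\mathbb Z$.

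For a large prime $p\equiv1\pmod L$, put
$$G=f|T_p=f|U_p+p^{k-1}f(pz).$$
This is a form on $\Gamma_1(L)$, so we can use Proposition 7 with $P=1$. Hypotheses 1 and 2, with $Y=O(p)$, follow from Lemma 4 as before.

All exponents of $G$ have the same fixed valuation, so hypothesis 3 only requires $\bar G\ne0$. Choose $\sigma\in\Gamma_0(L_\ell)$ with $x=\operatorname{ord}\overline{f|\sigma}<0$ and $p\mid c$. By Lemma 4, the reduction of $f(pz)|\sigma$ has order $px$, while that of $f|U_p|\sigma$ has order at least $-O(1/p)$. Hence $\overline{G|\sigma}\ne0$, and $\bar G\ne0$ by (Q).

Let $Z=N^3\log N$ and $p\in(Z,2Z]$. The form $G$ has only $O(1)$ nonpositive exponents. Proposition 7 therefore gives $\gg N$ positive integers $m\ll N^2\log N$ in $\operatorname{supp}\bar G$. For large $N$ we have $m<p$, so the coefficient of $q^m$ in $G$ is $\alpha(pm)$, and the products $pm$ are all distinct.

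There are $\gg NZ/\log Z\gg N^4$ such products, each of size $\ll N^5(\log N)^2$. Taking the largest admissible $N$ gives
$$S_f(X)\gg X^{4/5}(\log X)^{-8/5}.$$

**Periodic sequences.** Return to the original polar form $f$, and let $\pi$ be a sequence of period $h$. Fix a large prime $Q\equiv1\pmod{Lh}$. Put $f_1=f|U_Q-f$, a form on $\Gamma_1(LQ)$.

Choose $\sigma\in\Gamma_0(L_\ell)$ with $x=\operatorname{ord}\overline{f|\sigma}<0$ and $Q\mid a$. By Lemma 4, the term $j=0$ of $f|U_Q|\sigma$ has order $Qx$ after reduction. All other terms of $f_1|\sigma$ have order at least $-O(1)$. So $f_1$ is polar, and the bounds just proved apply to it.

If $\alpha(Qn)\not\equiv\alpha(n)$, then the reduction of $\alpha$ differs from $\pi$ at $n$ or at $Qn$, because $\pi(Qn)=\pi(n)$. This completes the proof. ∎

## 6. Applications

The series $\eta(24z)^{-1}=\sum p(n)q^{24n-1}$ is a form of weight $-1/2$ on $\Gamma_1(576)$.

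### Proof of Theorem 1, parts 1 and 2

We may pass to a subprogression. So we may assume that $1-24B$ is the square of an $\ell$-adic unit, which is automatic for $\ell=2,3$. We may also assume that the $\ell$-part $N$ of $24A$ is an even power of $\ell$. We claim that
$$f=\sum_{n\equiv B\ (A)}p(n)q^{24n-1}$$
is polar.

Let $A_1=A/A_\ell$. Then $f=\Pi_{24B-1}H$, where
$$H=\sum_{n\equiv B\ (A_1)}p(n)q^{24n-1}=\frac{24^{1/4}}{A_1}\sum_{j=0}^{A_1-1}\zeta_j\;\eta^{-1}\Big|\begin{pmatrix}24A_1&j\\0&A_1\end{pmatrix}$$
for certain roots of unity $\zeta_j$.

Choose $a$ prime to $6\ell$ with $(24B-1)a^2\equiv-1\pmod N$. Let $\sigma\in\mathrm{SL}_2(\mathbb Z)$ have first column $(a,24\ell^e)$, with $e$ large. In Lemma 4, the $j$th term has $m=24A_1^2$ and $g=24\gcd(j,A_1)$. Its contribution to $H|\sigma$ is therefore an integral series with unit leading coefficient and leading exponent $-\gcd(j,A_1)^2/A_1^2$.

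Only $j=0$ gives the exponent $-1$. Hence $\operatorname{ord}\overline{H|\sigma}=-1$. By Lemma 5, $f|\sigma=\Pi_{-1}(H|\sigma)$, which proves the claim.

Now apply Theorem 3(c) for $\ell=2$ and Theorem 3(b) for odd $\ell$. Use the periodic sequence that equals $r$ on the class $24B-1$ modulo $24A$ and $0$ elsewhere. For $\ell=2$, take $r=0$ and $r=1$ in turn. ∎

### Proof of Theorem 1, part 3

Choose $B$ with $\left(\frac{1-24B}{\ell}\right)=-1$. We use three known results.

* By Ahlgren and Ono [AO], the series $\sum_{n\equiv B\,(\ell)}p(n)q^{24n-1}$ is congruent modulo $\ell^j$ to a cusp form $f=\sum\alpha(n)q^n$ with integer coefficients and half-integral weight on $\Gamma_1(L)$, where the prime factors of $L$ are $2,3,\ell$. Multiplying by a power of $E_{\ell-1}^{\ell^j}$, we may assume that the weight is at least $5/2$.
* By Kiming and Olsson [KiO], a congruence $p(\ell n+B)\equiv0\pmod\ell$ for all $n$ forces $24B\equiv1\pmod\ell$. Hence $\bar f\ne0$.
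* There is a Galois number field $K\supset\mathbb Q(\zeta_{L\ell^j})$ such that $f|T(Q^2)\equiv2f\pmod{\ell^j}$ for every prime $Q\nmid L$ that splits completely in $K$. This is Serre's argument [Se2, §6], carried to half-integral weight as in [BO]. Indeed, the Shimura lifts of the character components of $f$ all lie in one lattice of cusp forms of integral weight. On that lattice $T_Q$ is $\ell$-adically close to $2$ whenever Frobenius at $Q$ is close to the identity in the finitely many associated Galois representations.

Every element of $\operatorname{supp}\bar f$ is prime to $6\ell$ and is not a square. By Lemma 10, the support meets infinitely many square classes. So we can choose $n_1$ in it with $\sqrt{n_1}\notin K$. By Chebotarev's theorem, some prime $Q\nmid L$ splits completely in $K$ and has $\left(\frac{n_1}Q\right)=-1$.

Let $f_1$ be the part of $f$ with exponents congruent to $n_1$ modulo $Q$. It is a holomorphic form on $\Gamma_1(LQ^2)$. Its reduction is nonzero and is supported on nonsquares prime to $LQ$. Lemma 10 and Theorem 3(a) give
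$$S_{f_1}(X)\gg X^{2/3}/\log X.$$

For $n\in\operatorname{supp}\bar f_1$, formula (1) and induction give
$$\alpha(Q^{2i}n)\equiv(2i+1)\,\alpha(n)\pmod{\ell^j},$$
a device taken from [BO]. Since $\alpha(n)$ is a unit, some $0\le i<\ell^j$ has $\alpha(Q^{2i}n)\equiv r\pmod{\ell^j}$. As $Q\equiv1\pmod{24\ell}$, this says that
$$p\Big(\frac{Q^{2i}n+1}{24}\Big)\equiv r\pmod{\ell^j}.$$
Distinct $n$ give distinct arguments, because $Q\nmid n$. Each argument is at most $Q^{2\ell^j}n$, and $Q$ is fixed. The bound follows. ∎

### Proof of Theorem 2

Take $f=\theta^3=\sum r_3(n)q^n$ and $L=4\ell$. We have $r_3(3)=8\not\equiv0\pmod\ell$ and $3\nmid L$. By Lemma 10 and Theorem 3(a), there are $\gg X^{2/3}/\log X$ integers $n\le X/4$ with $\ell\nmid r_3(n)$.

By Gauss's formula, $r_3(n)$ is a multiple of the class number of $\mathbb Q(\sqrt{-n})$. So for each such $n$, the discriminant $D$ of this field lies in $\mathcal D(X)$. A given $D$ arises from at most $\sqrt{X/|D|}$ integers $n\le X/4$. This proves the weighted bound.

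Now put $X=Z^4$, and suppose that $\#\mathcal D(t)<\delta t^{2/3}/\log t$ for all $t\in[Z,X]$. Partial summation gives
$$\sum_{D\in\mathcal D(X)}|D|^{-1/2}\le2X^{1/8}+O\Big(\delta\,\frac{X^{1/6}}{\log X}\Big).$$
For small $\delta$ and large $Z$, this contradicts the weighted bound. ∎

## References

[AB] S. Ahlgren and M. Boylan, *Coefficients of half-integral weight modular forms modulo $\ell^j$*, Math. Ann. 331 (2005).

[AO] S. Ahlgren and K. Ono, *Congruence properties for the partition function*, Proc. Natl. Acad. Sci. USA 98 (2001), 12882–12884.

[BGS] J. Bellaïche, B. Green and K. Soundararajan, *Non-zero coefficients of half-integral weight modular forms mod $\ell$*, Res. Math. Sci. 5 (2018); arXiv:1704.07440.

[Br] J. H. Bruinier, *Nonvanishing modulo $\ell$ of Fourier coefficients of half-integral weight modular forms*, Duke Math. J. 98 (1999).

[BO] J. H. Bruinier and K. Ono, *Coefficients of half-integral weight modular forms*, J. Number Theory 99 (2003).

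[DR] P. Deligne and M. Rapoport, *Les schémas de modules de courbes elliptiques*, in Lecture Notes in Math. 349, Springer, 1973.

[GOSS] K. Gomez, K. Ono, H. Saad and A. Singh, *Pentagonal number recurrence relations for $p(n)$*, arXiv preprint, November 2024.

[KiO] I. Kiming and J. B. Olsson, *Congruences like Ramanujan's for powers of the partition function*, Arch. Math. 59 (1992).

[KO] W. Kohnen and K. Ono, *Indivisibility of class numbers of imaginary quadratic fields and orders of Tate–Shafarevich groups of elliptic curves with complex multiplication*, Invent. Math. 135 (1999).

[M] B. Mazur, *Modular curves and the Eisenstein ideal*, Publ. Math. IHÉS 47 (1977).

[OS] K. Ono and C. Skinner, *Fourier coefficients of half-integral weight modular forms modulo $\ell$*, Ann. of Math. 147 (1998).

[PS] T. R. Parkin and D. Shanks, *On the distribution of parity in the partition function*, Math. Comp. 21 (1967).

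[R] C.-S. Radu, *A proof of Subbarao's conjecture*, J. Reine Angew. Math. 672 (2012).

[Se1] J.-P. Serre, *Formes modulaires et fonctions zêta $p$-adiques*, in Lecture Notes in Math. 350, Springer, 1973.

[Se2] J.-P. Serre, *Divisibilité de certaines fonctions arithmétiques*, Enseign. Math. 22 (1976).

[Sh] G. Shimura, *On modular forms of half integral weight*, Ann. of Math. 97 (1973).

[W] L. Wang, *New lower bounds for even and odd values of the partition function*, arXiv:2611.10899 (2026).
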